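\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\prf}{\noindent{\bf Proof:\,\,}}
\newcommand{\myqed}{{\bf QED}\medskip}
\begin{document}

\title[Infinite families of harmonic maps]{Infinite families of harmonic maps without rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Corlette and Wald traced the infinite sequences of rotationally symmetric harmonic maps between spheres to a reflection of the target and a singular map of infinite index. We show that this mechanism works for the full partial differential equation. Let $3\le n\le6$. On any compact oriented Riemannian $n$-manifold with boundary, every smooth boundary map of nonzero degree into the equator of $S^n$ has infinitely many smooth harmonic extensions. For every metric on $\R P^n$ there are infinitely many smooth harmonic maps of odd degree to the round $\R P^n$. The energies $c_j$ of these maps increase to the least energy $E_\infty$ of a singular map into the equator. For $n=3$ we prove that $(E_\infty-c_j)^{1/j}\to\exp(-2\pi/(\sqrt7\,N))$, where $N$ is the largest number of singular points of a minimizer into the equator.
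\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

For $3\le n\le6$, Bizo\'n \cite{B} and Bizo\'n and Chmaj \cite{BC} found infinite sequences of harmonic self-maps of the round sphere $S^n$ which approach a singular map onto the equator. J\"ager and Kaul \cite{JK} had met the same behavior, in the same dimensions, for maps from the unit ball to $S^n$ which send the boundary isometrically onto the equator. All of these maps are rotationally symmetric.

Corlette and Wald \cite{CW}, noting that similar sequences occur in Einstein--Yang--Mills theory, looked for a cause which would not depend on the details of the equations. They found it in the reflection across the equator, together with the infinite index of the singular map. Their proof, however, is carried out for an ordinary differential equation. It relies on the Palais--Smale condition, on the reflection having a single fixed point, and on an explicit formula for that point. Siffert \cite{S} obtained further families from ordinary differential equations. Recently Fu, Hong and Wang \cite{FHW} combined the reflection with a Ginzburg--Landau approximation to produce infinitely many harmonic self-maps of the round $S^n$, $n\geq 3$, in every nonzero degree, and computed the exponential rate at which the energies converge. They work in a class of equivariant maps, in which the singular minimizer is explicit and essentially unique. For arbitrary closed domains, Karpukhin and Stern \cite{KS} constructed a nonconstant stationary harmonic map into each sphere of dimension at least three, and asked how many harmonic maps there are.

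We prove here that the infinite families have nothing to do with rotational symmetry. Let $M$ be a compact Riemannian manifold of dimension $3\le n\le6$. Consider maps into $S^n$ or $\R P^n$, with boundary values in the equator and, in the second case, a prescribed action on the fundamental group. Suppose that some map which minimizes the energy among maps into the equator is singular, and call its energy $E_\infty$. Then there are smooth harmonic maps $u_j$ with energies $c_j<E_\infty$ and $c_j\to E_\infty$ (Theorem \ref{exist}). Topology often forces the singularity, and then the conclusion holds for every metric, with no genericity or nondegeneracy assumption. In particular, there is an analogue of the odd sequence of \cite{BC} for every antipodally invariant metric on the domain sphere.

In dimension three, minimizers into $S^2$ have isolated point defects \cite{SU1,BCL,AL}. Neither the minimizers nor the number of their defects is known explicitly in general, and they need not be unique. Nevertheless, if $N$ is the largest number of defects of a minimizer, we show that
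\[
\lim_{j\to\infty}\frac1j\log\frac1{E_\infty-c_j}=\frac{2\pi}{\sqrt7\,N}
\]
(Theorem \ref{rate}). The metric and the boundary values enter this limit only through the integer $N$. Thus the energies of smooth harmonic maps count the singularities of minimizing ones.

The idea is as follows. Near a defect, the second variation normal to the equator is a Schr\"odinger form with potential $-2/|x|^2$. It acquires one negative direction each time $\log|x|$ decreases by $2\pi/\sqrt7$. Using all of these directions down to the scale $r$, at all $N$ defects, one obtains a sphere of maps, invariant under the reflection, on which the energy lies below $E_\infty$ by a multiple of $r$. Two things remain to be done. The minimax values of such spheres must be realized by maps which are smooth up to the boundary. For this we use the approximation scheme of \cite{KS,FHW} and the regularity theorem of Li \cite{Li}, and add a boundary analysis. The harder task is to show that no other family does substantially better, although its defects may move at almost no cost and the minimizers may be degenerate. We do this by following the defects of an arbitrary competitor through successively smaller scales, and then applying the Borsuk--Ulam theorem.

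We do not prescribe the degrees of the $u_j$, and we do not claim that the maps themselves converge to a minimizer. The Einstein--Yang--Mills equations are not treated.

Section 1 sets up the problem and proves compactness for approximate solutions of bounded index. Section 2 concerns the singular minimizers. The infinite families are constructed in \S3, and the rate is found in \S4.

\section{Preliminaries}

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $3\le n\le6$, with smooth and possibly empty boundary. Let $L$ be a Euclidean line bundle over $M$, with its flat connection. A unit section of $L\otimes\R^{n+1}$ is locally a map to $S^n$. Globally it defines a map to $\R P^n$, or to $S^n$ if $L$ is trivial. We write sections as $u=(u',f)$, where $u'$ has values in $L\otimes\R^n$ and $f$ in $L$. The reflection is $\sigma(u',f)=(u',-f)$.

Fix a smooth unit section $\phi$ of $L\otimes\R^n$ over $\partial M$. Let $\cH$ be the affine space of $H^1$ sections equal to $(\phi,0)$ on $\partial M$, and put
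\[
\cU=\{u\in\cH:|u|=1\},\qquad \cW=\{u\in\cU:f=0\},
\]
\[
E(u)=\int_M|du|^2,\qquad E_\infty=\min_{\cW}E .
\]
The set $\cW$ is not empty, since we may extend $\phi$ to a section transverse to zero and normalize it. A \emph{minimizer} will mean an element of $\cW$ with energy $E_\infty$. Every minimizer is singular in the following two cases, because $\cW$ has no continuous element:
\begin{enumerate}
\item[(a)] $L$ is trivial, $M$ is oriented, and $\phi:\partial M\to S^{n-1}$ has nonzero degree;
\item[(b)] $M$ is closed and $w_n(L\otimes\R^n)=w_1(L)^n\ne0$.
\end{enumerate}

Choose a smooth function $P$ on $[0,\infty)$ which equals $\frac12(1-t)^2$ on $[0,2]$, has $P'>0$ on $(1,\infty)$, and is linear for large $t$. For $0<\eps\le1$ define
\[
E_\eps(u)=\int_M|du|^2+\eps^{-2}P(|u|^2),\qquad u\in\cH .
\]
This functional is $\sigma$-invariant, coercive and $C^2$. Its gradient is a compact perturbation of an isomorphism, so it satisfies the Palais--Smale condition and its Hessians are Fredholm. A critical point is smooth, and has $|u|\le1$ by the maximum principle. With
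\[
q=1-|u|^2,\qquad\lambda=\eps^{-2}q,\qquad e=|du|^2+\tfrac12\lambda q ,
\]
it satisfies
\begin{equation}\label{el}
-\Delta u=\lambda u,\qquad |du|^2=\lambda|u|^2-\tfrac12\Delta q,\qquad e\le C\eps^{-2}.
\end{equation}

We recall the monotonicity and small energy estimates of \cite{CS,CL}, with the reasons for them. The outward derivative $\partial_\nu q$ is nonpositive on $\partial M$. Hence \eqref{el} gives, for every Lipschitz function $\zeta$,
\begin{equation}\label{lam}
\int\zeta^2\lambda\le C\int\big(\zeta^2e+|d\zeta|^2\big).
\end{equation}
The tensor $T=eg-2\,du\otimes du$ is divergence free. Extend $\phi$ smoothly over $M$. For a vector field $X$ tangent to $\partial M$,
\begin{equation}\label{stress}
\int\langle T,\nabla X\rangle=-2\int_{\partial M}\partial_\nu u\cdot X\phi
=-2\int\big(du\cdot d(X\phi)-\lambda u\cdot X\phi\big).
\end{equation}
Take coordinates on a ball or half-ball in which $g$ is Euclidean at the origin. Put $t=|x|/r$, $\chi(t)=(1-t^2)_+^2$ and $\Theta(r)=r^{2-n}\int\chi(t)e$. With $X=\chi(t)x$, \eqref{lam} and \eqref{stress} give
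\begin{equation}\label{mono}
r\Theta'=r^{2-n}\int\big(2t|\chi'||\partial_{|x|}u|^2+\chi\lambda q\big)+O(r)(1+\Theta+r|\Theta'|).
\end{equation}
So $\Theta'\ge-C(1+\Theta)$ for small $r$. Combining interior and boundary centers, we get for all $x\in M$ and small $r\le R$
\begin{equation}\label{morrey}
r^{2-n}\int_{B_r(x)}e\le C\Big(R+R^{2-n}\int_{B_R(x)}e\Big).
\end{equation}
Furthermore, there is $\eta_0>0$ such that for small $r$
\begin{equation}\label{small}
r^{2-n}\int_{B_r(x)}e\le\eta_0\quad\Longrightarrow\quad e+\lambda\le Cr^{-2}\ \text{ on }B_{r/4}(x).
\end{equation}
Indeed, suppose that $e\le4$ on a unit ball after rescaling. If the rescaled $\eps$ is small, then $-\Delta q+\eps^{-2}q\le8$ there, and $q=0$ on $\partial M$. By comparison, $\lambda$ is bounded on a smaller ball, as it trivially is when $\eps$ is not small. Thus $u$ is bounded in $C^{1,\alpha}$ and $e$ is equicontinuous, uniformly in $\eps$. Rescaling at a weighted maximum of $e$ and using \eqref{morrey} gives \eqref{small}.

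\begin{lemma}\label{stab}
If a critical point of $E_\eps$ is stable in an interior ball $B$, then $\int\zeta^2e\le C(n)\int|d\zeta|^2$ for all $\zeta\in C_c^\infty(B)$.
\end{lemma}
\prf Half the Hessian is $\int|dV|^2-\lambda|V|^2+2\eps^{-2}(u\cdot V)^2$. Sum this over the fields $V=\zeta(a-(a\cdot u)u)$, where $a$ runs through an orthonormal basis of $\R^{n+1}$, and eliminate $|du|^2$ by \eqref{el}. The result is
\[
0\le\int(n+q^2)|d\zeta|^2+2\zeta\,d\zeta\cdot dq-\tfrac12\zeta^2|dq|^2-(n+q^2-2|u|^2)\lambda\zeta^2 .
\]
Hence $(n-2)\int\lambda\zeta^2\le(n+3)\int|d\zeta|^2$. By \eqref{el} again, $\int\zeta^2|du|^2\le\int\lambda\zeta^2+2\int|\zeta||d\zeta||du|$, and the lemma follows. \myqed

We shall use the following theorem of Li \cite{Li}: for $3\le k\le6$, the singular set of a stable stationary harmonic map into $S^k$ has codimension at least $k+1$. In our situation such a map is therefore smooth. For $k\le5$ see also \cite{SU3,HW,LW}.

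The interior part of the next proposition is due to Karpukhin and Stern \cite{KS}. We prove it by the capacity argument of \cite{HW}. At the boundary we adapt the blow-up procedure of Lin \cite{Lin}.

\begin{prop}\label{compact}
Let $u_i$ be critical points of $E_{\eps_i}$ with $\eps_i\to0$, bounded energy, and index at most $I$. A subsequence converges in $C^1(M)$ to a smooth harmonic $u\in\cU$ of index at most $I$, and $E_{\eps_i}(u_i)\to E(u)$.
\end{prop}
\prf By a \emph{blow-up} we mean a subsequence rescaled by lengths $t_i\to0$ with $\eps_i/t_i\to0$. It has locally bounded energy by \eqref{morrey}, and index at most $I$. For the original sequence or a blow-up, pass to a subsequence so that $u_i\rightharpoonup u$ and the energy measures converge to $\mu$. Let $\Sigma$ be the set of $x$ such that $\mu(\overline{B_r(x)})\ge\eta_0r^{n-2}$ for all radii allowed in \eqref{small}. It is closed and has locally finite $(n-2)$-dimensional measure. Off $\Sigma$, the $\lambda_i$ are locally bounded, $u_i\to u$ in $C^1$, and $e_i\to|du|^2$. We must show that $\Sigma$ is empty.

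\emph{Step 1. $\Sigma$ has no interior point, for the original sequence or any blow-up.} With at most $I$ exceptions, each interior point lies in a ball on which infinitely many $u_i$ are stable. There $\int\zeta^2d\mu\le C\int|d\zeta|^2$, by Lemma \ref{stab}. Since $\Sigma$ has zero capacity and $\mu$ has no atoms, $\mu$ vanishes on the interior part of $\Sigma$. So in the interior $\mu=|du|^2dv_g$, the convergence is strong, and $u$ is a stationary harmonic map.

A bounded $H^1$ field $V\perp u$ of compact support can be approximated by such fields vanishing near $\Sigma$. For these, the fields $V-|u_i|^{-2}(V\cdot u_i)u_i$ converge to $V$ in $H^1$, and $\lambda_i\rightharpoonup|du|^2$ on their supports by \eqref{el}. Thus $u$ has index at most $I$. It is then stable near each point, for otherwise, cutting off near that point, we would find infinitely many negative directions with disjoint supports. By Li's theorem $u$ is smooth in the interior. Hence $\mu$ has density zero there, which proves the claim.

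\emph{Step 2. Reduction at the boundary.} Suppose that $\Sigma$ contains a point of $\partial M$. Along any rescaling with $t_i\to0$ the metric becomes flat and the boundary values become constant. So \eqref{lam} and \eqref{stress} give
\begin{equation}\label{flat}
\int e_i\operatorname{div}X-2\,\partial_au_i\cdot\partial_bu_i\,\partial_aX^b\longrightarrow0
\end{equation}
for compactly supported $X$ tangent to the boundary. By monotonicity, the function $\Theta$ formed from $\mu$ at our point has a limit as $r\to0$. A diagonal choice therefore gives a blow-up on a half-space with $0\in\Sigma$, for which the limiting $\Theta$ is constant. By \eqref{mono}, $|x\cdot\nabla u_i|^2$ and $\lambda_iq_i$ tend to zero in $L^1_{loc}$.

Among the blow-ups with these properties, choose one for which the space $\Pi$ of boundary directions $a$ with $\partial_au_i\to0$ in $L^2_{loc}$ has the largest dimension. By \eqref{flat}, $\mu$ is homogeneous and invariant under translations in $\Pi$. If $\Sigma$ contained a point $a\notin\Pi$, then $a$ would lie on the boundary, by Step 1. Repeating the construction at $a$ would add the direction $a$ to $\Pi$. Hence $\Sigma=\Pi$, and $\dim\Pi\le n-2$.

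\emph{Step 3. The case $\dim\Pi\le n-3$.} Here $\mu(\Pi)=0$ by \eqref{morrey}, so $u$ is not constant. It is determined by a smooth harmonic map $\psi$ on a closed hemisphere of dimension $k\ge2$, constant on the boundary. Pairing its stress tensor with the gradient of the height function $h\ge0$ gives
\[
-(k-2)\int h|d\psi|^2=\int_{\{h=0\}}|\partial_\nu\psi|^2 .
\]
So $\partial_\nu\psi=0$, and $\psi$ is constant by unique continuation. This is a contradiction.

\emph{Step 4. The case $\dim\Pi=n-2$.} Write $x=(y,z)$ with $y\in\Pi$. By the weak $L^1$ bound for the maximal function, there are $y_i$ with $|y_i|\le1$ and
\[
\sup_{t\le1}\ t^{2-n}\int_{|y-y_i|<t,\ |z|<2}|\partial_yu_i|^2\longrightarrow0 .
\]
Since $\Pi=\Sigma$, there are $t_i\to0$ such that
\[
\max_{|z|\le1}\ t_i^{2-n}\int_{B_{t_i}(y_i,z)}e_i=2^{-n}\eta_0 ,
\]
and the maximum is attained at points $z_i\to0$. By \eqref{el}, $\eps_i/t_i$ is bounded. The distance from $(y_i,z_i)$ to the boundary is $O(t_i)$, for otherwise rescaling by this distance would contradict Step 1.

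Now rescale by $t_i$ about $(y_i,z_i)$. The $y$-derivatives tend to zero in $L^2_{loc}$, so by \eqref{flat} the limit measure is invariant in $y$. Thus \eqref{small} applies on every ball of radius $\frac12$. We obtain a nonconstant $C^1_{loc}$ limit $v(z)$ on a half-plane, equal to a constant unit vector on the edge. It solves either \eqref{el} or the harmonic map equation, and has finite energy by \eqref{morrey}. Pair its stress tensor with the unit normal field, cut off at distance $R$. This gives $\int|\partial_\nu v|^2\le C/R$, the integral being over the part of the edge in $B_R$. So $\partial_\nu v=0$, and unique continuation again gives a contradiction.

Hence $\Sigma$ is empty. The limit is $C^{1,\alpha}$, and so smooth, up to the boundary. Its index was bounded in Step 1. \myqed

\section{The singular minimizers}

The Hessian of $E$ at $w\in\cW$, in the direction normal to the equator, is twice
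\[
Q_w(f)=\int_M|df|^2-|dw|^2f^2 .
\]

\begin{lemma}\label{index}
If a minimizer $w$ is singular, then for every $j$ there are $j$ Lipschitz sections of $L$, with disjoint compact supports in the interior of $M$, on which $Q_w$ is negative.
\end{lemma}
\prf The singularities of $w$ are interior \cite{SU2}. By the dimension reduction of \cite{SU1}, some sequence of rescalings of $w$ converges strongly in $H^1_{loc}$ to a map $\psi(x/|x|)$ on $\R^{k+1}\times\R^{n-k-1}$. Here $2\le k\le5$, and $\psi$ is a nonconstant smooth harmonic map on $S^k$. It suffices to find the test functions for this limit.

Put $a=|d\psi|$. As in \cite{SU3}, the Bochner formula gives
\[
\int_{S^k}|da|^2+(k-1)a^2\le\frac{k-1}k\int_{S^k}a^4,
\]
and so $\int|da|^2-a^4\le-k\int a^2$. The sharp constant in Hardy's inequality on $\R^{k+1}$ is $(k-1)^2/4$, which is less than $k$. Hence the form is negative on $a(x/|x|)b(|x|)$ for some $b\in C_c^\infty(0,\infty)$. Multiply by a slowly varying cutoff in the other variables, and take $j$ dilates with disjoint supports. \myqed

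For the rest of this section $n=3$. We shall need minimizers of $\int|dv|^2+H\cdot v$ among maps into $S^2$, where $H$ is bounded. We call them \emph{forced minimizers}. A \emph{hedgehog} is a map $A(x-a)/|x-a|$ with $A\in O(3)$. The following facts are standard. The term containing $H$ is of lower order, and the boundary data are always smooth.
\begin{enumerate}
\item[(F1)] A forced minimizer is $C^{1,\alpha}$ off a finite set $\sing v$ of interior points. At each of these the degree is $\pm1$ and $s^{-1}\int_{B_s}|dv|^2\to8\pi$. If $s$, $s^2\sup_{B_s}|H|$ and $s^{-1}\int_{B_s}|dv|^2$ are small, then $v$ satisfies scale invariant $C^{1,\alpha}$ bounds on $B_{s/2}$ \cite{SU1,SU2,BCL}.
\item[(F2)] Consider maps into $S^2$ which minimize on balls or half-balls up to errors tending to zero, with convergent metrics, boundary data and bounded forcing terms. Their energies are locally bounded, and a subsequence converges strongly in $H^1_{loc}$ to a map which is locally minimizing for the limiting problem \cite{HL,HKL,Lu}.
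\item[(F3)] A locally energy minimizing map $\R^3\to S^2$ is a constant or a hedgehog. On a half-space, with constant boundary values, it is constant \cite{AL,SU2}.
\end{enumerate}
We write $\rho_v=\min\{1,\dist(\cdot,\sing v)\}$, and let $N$ be the supremum of $\#\sing w$ over all minimizers $w$.

\begin{defn}
A forced minimizer $v\in\cW$ is $\delta$-minimal if $E(v)\le E_\infty+\delta$, and $E(v)\le E(\tilde v)+\delta s$ whenever $\tilde v\in\cW$ agrees with $v$ outside a ball of radius $s$.
\end{defn}

\begin{lemma}\label{almost}
The number $N$ is finite, and there are positive constants $\delta_0,s_0,c,C_0$ with the following properties.
\begin{enumerate}
\item A $\delta_0$-minimal map has at most $N$ singular points. They are at distance at least $s_0$ from each other and from $\partial M$.
\item If $v,\tilde v$ are $\delta_0$-minimal, $x\in\sing v$, $s\le s_0$, and $B_s(x)$ misses $\sing\tilde v$, then $\int_{B_s(x)}|v-\tilde v|^2\ge cs^3$.
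\item Given $\Lambda,\eta>0$, there are $\delta',s'>0$ such that every $\delta'$-minimal $v$ with $|H|\le2\Lambda\rho_v^{-2}$ satisfies
\[
\rho_v^2|dv|^2\le C_0\ \text{ on }M,\qquad\big|\rho_v^2|dv|^2-2\big|\le\eta\ \text{ where }\rho_v\le s'.
\]
\end{enumerate}
\end{lemma}
\prf Let $v_k$ be $\delta_k$-minimal, with $\delta_k\to0$. A subsequence converges strongly to a minimizer. By (F2) and (F3), any rescalings by lengths tending to zero subconverge strongly to a constant or a hedgehog.

Suppose that $x_k\in\sing v_k$, and that the least $s_k$ with $s_k^{-1}\int_{B_{s_k}(x_k)}|dv_k|^2=4\pi$ tends to zero. Rescale by $s_k$. The limit has normalized energy at least $4\pi$ on all balls $B_s(0)$ with $s\le1$. It is therefore a hedgehog centered at $0$, whose energy on $B_1$ is $8\pi$ and not $4\pi$. This is impossible. Consequently, in each of our limits, a limit of singular points is singular. Conversely, every singular point of a limit is a limit of singular points, because the distributional Jacobian is continuous under strong $H^1$ convergence.

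Two singular points therefore cannot approach each other, and a singular point cannot approach $\partial M$. Otherwise we could rescale by the distance and contradict (F3). This proves that $N<\infty$, and (1). If (2) failed for $\delta_0,s_0,c\to0$, rescaling by $s$ would give two limits equal on $B_1$, of which one is singular at $0$ and the other is not.

For (3), take regular points $x_k$. If $\rho_{v_k}(x_k)\to0$, rescale by this number. The forcing is bounded near $x_k$, so (F1) gives $C^1$ convergence there to a hedgehog, and $\rho_{v_k}^2|dv_k|^2(x_k)\to2$. Otherwise this quantity subconverges to a value of $\rho_w^2|dw|^2$ for a minimizer $w$. Applied to minimizers themselves, this argument shows that such values are bounded. Any $C_0$ larger than both $2$ and their supremum will do. \myqed

\section{Minimax values and harmonic maps}

Let $\Gamma_j$ be the set of continuous maps $\gamma:S^{j-1}\to\cH$ with $\gamma(-a)=\sigma\gamma(a)$. Define
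\[
c_{j,\eps}=\inf_{\gamma\in\Gamma_j}\max_{a}E_\eps(\gamma(a)),\qquad c_j=\sup_{\eps}c_{j,\eps}=\lim_{\eps\to0}c_{j,\eps}.
\]
Clearly $c_1\le c_2\le\dots\le E_\infty$. A map $\Psi$ with values in a vector space will be called \emph{odd} if $\Psi\circ\sigma=-\Psi$.

\begin{lemma}\label{borsuk}
If $\Psi:L^2(L\otimes\R^{n+1})\to\R^{j-1}$ is continuous and odd, there is $u\in\cU$ with $\Psi(u)=0$ and $E(u)\le c_j$.
\end{lemma}
\prf By the Borsuk--Ulam theorem there are $u_\eps\in\cH$ with $\Psi(u_\eps)=0$ and $E_\eps(u_\eps)\le c_j+\eps$. Take a limit, weakly in $H^1$ and strongly in $L^2$. \myqed

\begin{thm}\label{exist}
Let $3\le n\le6$, and suppose that some minimizer is singular. Then $c_j<E_\infty$ for all $j$, and $c_j\to E_\infty$. For each $j$ there is a harmonic $u_j\in\cU$, smooth up to the boundary, with $E(u_j)=c_j$ and index at most $j-1$.
\end{thm}
\prf Let $w$ be a singular minimizer, and take $f_1,\dots,f_j$ from Lemma \ref{index}. For $a\in S^{j-1}$ put $f_a=\sum a_kf_k$ and $\gamma(a)=((1-t^2f_a^2)^{1/2}w,\,tf_a)$. Then
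\begin{equation}\label{test}
E(\gamma(a))=E_\infty+t^2\int\Big(\frac{|df_a|^2}{1-t^2f_a^2}-|dw|^2f_a^2\Big).
\end{equation}
Taking $t$ small shows that $c_j<E_\infty$.

Next apply Lemma \ref{borsuk} to the first $j-1$ coefficients of $f$ in an orthonormal basis of $L^2(L)$, as in \cite{FHW}. The resulting maps subconverge weakly to an element of $\cW$, so $\lim c_j\ge E_\infty$.

In the same way, the minimum $m_\eps$ of $E_\eps$ on $\{f=0\}$ tends to $E_\infty$. Fix $j$, and let $\eps$ be so small that $c=c_{j,\eps}<m_\eps$. Then $\sigma$ acts freely on $\{E_\eps<m_\eps\}$, and $E_\eps$ descends to the quotient manifold. Nearly optimal elements of $\Gamma_j$ descend to maps of $\R P^{j-1}$ into this quotient.

There is a critical point at level $c$ with index at most $j-1$, by the usual argument \cite{LS}. If there were none, the Palais--Smale condition would show that all critical points with values near $c$ have index at least $j$. A $C^2$-small perturbation makes them nondegenerate and preserves this property \cite{MP}. A sublevel set above $c$ is then obtained from one below $c$ by attaching cells of dimension at least $j$. So a nearly optimal map of $\R P^{j-1}$ can be deformed below $c$. Lifting the deformation contradicts the definition of $c$.

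Letting $\eps\to0$ and applying Proposition \ref{compact} gives $u_j$. \myqed

\begin{cor}
Let $3\le n\le6$, and let the metric on $M^n$ be arbitrary.
\begin{enumerate}
\item If $M$ is oriented, every smooth map $\partial M\to S^{n-1}\subset S^n$ of nonzero degree has infinitely many smooth harmonic extensions $M\to S^n$.
\item If $M$ is closed and some $\alpha\in H^1(M;\mathbb Z_2)$ has $\alpha^n\ne0$, there are infinitely many smooth harmonic maps $M\to\R P^n$ of nonzero degree modulo two.
\end{enumerate}
In each case the energies can be taken distinct and bounded.
\end{cor}

For $M=\R P^n$, these maps lift to odd harmonic maps from $S^n$, with any given antipodally invariant metric, to the round $S^n$.

\section{The rate of convergence}

From now on $n=3$. Our aim is to construct odd maps, with as few components as possible, which do not vanish on a given sublevel set of $E$ in $\cU$. These sublevel sets are compact in $L^2$, and we use the $L^2$ topology throughout.

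For a section $f$ of $L$ with $|f|\le1$, put
\[
\tau(f)=\Big(\int_Mf^8\Big)^{1/3}.
\]
One should think of $\tau$ as the diameter of the region in which $u$ is far from the equator. If $v$ is $\delta_0$-minimal, splitting the integral at $\rho_v=\tau$ and using the Cauchy--Schwarz inequality gives
\begin{equation}\label{quartic}
\int f^4\rho_v^{-2}\le C\tau(f).
\end{equation}
Sobolev's inequality gives $\tau(f)\le C\|f\|^2_{H^1}$. The sections which satisfy a reverse inequality can be detected by a bounded number of odd functions, however many scales are involved.

\begin{lemma}\label{sparse}
For each $A$ there is an integer $G$ with the following property. Let $Y=-Y$ be a compact set of nonzero sections with $|f|\le1$ and $\|f\|_{H^1}^2\le A\tau(f)$. Then there is a continuous odd map $Y\to\R^G\setminus\{0\}$.
\end{lemma}
\prf Consider first $Y_s=\{f\in Y:s\le\tau(f)\le2s\}$. On it $\int f^8\ge s^3$ and $\int f^6\le CA^3s^3$. So for some $b=b(A)>0$ the set $\{|f|\ge4b\}$ has measure at least $s^3/2$.

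Cover $M$ with bounded overlap by balls $B_1,B_2,\dots$ of radius $\theta s$. Trivialize $L$ on each, and let $a_k$ be the mean of $f$ on $B_k$. By Poincar\'e's inequality, $\sum\int_{B_k}|f-a_k|^2\le CA\theta^2s^3$. If $\theta=\theta(A)$ is small, it follows that some $|a_k|\ge2b$. The bound on $\int f^6$ shows that $|a_k|>b$ for at most $G_0(A)$ indices. Since Vandermonde matrices are invertible, the $G_0$ odd functions
\[
\sum_kk^l\operatorname{sign}(a_k)(|a_k|-b)_+,\qquad0\le l<G_0,
\]
have no common zero on $Y_s$.

The sets $Y_{2^{i}}$ with $i$ even are disjoint, as are those with $i$ odd. We thus get an odd nonvanishing map into $\R^{G_0}$ on each of the two unions. Extend both to $Y$ by Tietze's theorem and take their odd parts. Together they give the lemma, with $G=2G_0$. \myqed

Fix $0<\eta\le\frac1{20}$ and put $\Lambda=9C_0$. Constants may now depend on $\eta$. For $u\in\cU$ let
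\[
\hat u=\frac{u'}{\max\{|u'|,\frac12\}},\qquad\text{so that }|\hat u|\le1,\quad|\hat u-u'|\le f^2 .
\]
The next definition assigns defects to a map $u$ which satisfies no equation.

\begin{defn}
A $\delta$-fit for $u$ at scale $r$ is a $\delta_0$-minimal map $v$ such that
\[
E(v)+\int\omega|v-\hat u|^2\le E_\infty+\delta r,\qquad\text{where }\omega=\Lambda(\rho_v+r)^{-2}.
\]
A relaxation of the fit is a map $\bar v$ which minimizes $E(\bar v)+\int\omega|\bar v-\hat u|^2$ over $\cW$, with the weight $\omega$ held fixed.
\end{defn}

Scales are always assumed to be much smaller than $s_0$. Two finite sets are \emph{$r$-close} if there is a bijection between them which moves each point by less than $r$.

\begin{lemma}\label{fits}
If $\delta$ is small enough, the following statements hold for any $2\delta$-fit $v$ for $u$ at scale $r$.
\begin{enumerate}
\item If $\tilde v$ is a $2\delta$-fit for $u$ at a scale $\tilde r\le r$, then $\sing v$ and $\sing\tilde v$ are $r$-close.
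\item A relaxation $\bar v$ is $\delta_0$-minimal, $\sing\bar v$ and $\sing v$ are $r$-close, and $\bar v$ satisfies the estimates of Lemma \ref{almost}(3).
\end{enumerate}
\end{lemma}
\prf Let $x$ be a singular point of one of $v,\tilde v$. Let $s$ be the smaller of $s_0$ and the distance from $x$ to the singular set of the other. If $s\ge r$, both weights are at least $cs^{-2}$ on $B_s(x)$. Since $E\ge E_\infty$ on $\cW$, Lemma \ref{almost}(2) gives
\[
cs^3\le\int_{B_s(x)}|v-\tilde v|^2\le Cs^2\delta r ,
\]
which is false for small $\delta$. So $s<r$, and (1) follows from Lemma \ref{almost}(1).

The map $\bar v$ is a forced minimizer with $H=-2\omega\hat u$, and
\begin{equation}\label{relax}
E(\bar v)+\int\omega|\bar v-\hat u|^2\le E_\infty+2\delta r .
\end{equation}
A change of $\bar v$ in a ball of radius $s$ lowers $E$ by at most $\min\{2\delta r,Cr^{-2}s^3\}\le C\delta^{2/3}s$. So $\bar v$ is $C\delta^{2/3}$-minimal. The proof of (1) now applies to $v$ and $\bar v$. It gives $\rho_{\bar v}\le\rho_v+r$, and hence $|H|\le2\Lambda\rho_{\bar v}^{-2}$. \myqed

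Fix such a $\delta$. Define $\ell$ by
\[
\frac14+\frac{\pi^2}{\ell^2}=2+5\eta ,
\]
so that $\ell\to2\pi/\sqrt7$ as $\eta\to0$. Fix a small $s_1$, much less than $s_0$ and $s'$. Given a finite set $p\subset M$ and integers $J,K$, we consider two groups of linear conditions on $f$:
\begin{enumerate}
\item[(T1)] $f$ is orthogonal to the first $J$ eigensections of the Laplacian on $L$, with Dirichlet conditions if $\partial M\neq\emptyset$;
\item[(T2)] in normal coordinates about each point of $p$, $f$ has mean zero on the spheres of radii $s_1e^{-k\ell}$, $0\le k\le K$.
\end{enumerate}
The main estimate says that, under these conditions, a fit can be refined until its scale reaches $\tau$.

\begin{prop}\label{main}
There are $J_0,C_1$ and $\delta_1\in(0,1)$, independent of $K$, with the following property. Let $u\in\cU$ have $E(u)\le E_\infty$, and let $v$ be a $\delta$-fit for $u$ at a scale $r$ with $s_1e^{-K\ell}\le r\le\delta_1$. Suppose that (T1) holds with $J\ge J_0$, and that (T2) holds for a set $p$ which is $r$-close to $\sing v$. Then
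\begin{equation}\label{gap}
E_\infty-E(u)+\|f\|_{H^1}^2\le C_1(r+\tau(f)).
\end{equation}
If moreover $\tau(f)\le\delta_1r$, then $u$ has a $\delta$-fit at scale $r/2$.
\end{prop}
\prf Let $\bar v$ be a relaxation of $v$, and write $\rho=\rho_{\bar v}$ and $\tau=\tau(f)$. By Lemma \ref{fits} and the choice of $\Lambda$,
\begin{equation}\label{weights}
|d\bar v|^2\le C_0\rho^{-2},\qquad c\le\omega\le\Lambda\rho^{-2},\qquad|d\bar v|^2\le\omega\ \text{ where }\rho\ge r .
\end{equation}

\emph{Step 1. A Hardy inequality.} In the Euclidean ball $B_{s_1}$ about a point of $p$, write $f=f_0+f_1$, where $f_0$ is the spherical mean. Between two consecutive spheres of (T2), the function $|x|^{1/2}f_0$ vanishes at both ends of an interval of length $\ell$ in $\log|x|$. Hence $\int|df_0|^2\ge(2+5\eta)\int f_0^2/|x|^2$ on each such shell. For $f_1$, the angular derivatives contribute the constant $2$ and the radial derivative contributes $\frac14$:
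\[
\int_{B_{s_1}}|df_1|^2\ge\frac94\int_{B_{s_1}}\frac{f_1^2}{|x|^2}-\frac1{2s_1}\int_{\partial B_{s_1}}f_1^2 .
\]
Let $D=\dist(\cdot,p)$. Since $s_1$ is small, we obtain for the metric $g$
\[
(2+4\eta)\int_{r\le D\le s_1}\frac{f^2}{D^2}\le\int_M|df|^2+C\int_{D=s_1}f^2 .
\]
The sets $p$ and $\sing\bar v$ are $2r$-close. Choose $R_0$ large. On $\{\rho\ge R_0r\}$ we then have $D\ge r$, and $|d\bar v|^2\le(2+2\eta)D^{-2}$ where $D\le s_1$, while $|d\bar v|^2\le C$ elsewhere. If $J_0$ is large, (T1) and the trace inequality bound $\int_Mf^2+\int_{D=s_1}f^2$ by as small a multiple of $\int|df|^2$ as we wish. Therefore
\begin{equation}\label{hardy}
Q_{\bar v}(f)\ge c\|f\|_{H^1}^2-\int_{\rho\le R_0r}|d\bar v|^2f^2\ge c\|f\|^2_{H^1}-C(r\tau)^{1/2},
\end{equation}
the last step by \eqref{quartic}.

\emph{Step 2. Expansion of the energy.} Put $z=u-\bar v=(z',f)$. Let $\top$ denote projection onto the tangent plane of $S^2$ at $\bar v$. Since $u$ and $\bar v$ have unit length,
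\[
\bar v\cdot z=-\tfrac12|z|^2,\qquad|z'|^2=|z^\top|^2+\tfrac14|z|^4 .
\]
The Euler--Lagrange equation for $\bar v$ is $-\Delta\bar v=|d\bar v|^2\bar v+\omega\hat u^\top$. Testing it with $z'$ gives the identity
\begin{equation}\label{identity}
E(u)-E(\bar v)=\int|dz|^2-|d\bar v|^2|z|^2+2\omega\,\hat u^\top\cdot z' .
\end{equation}
Now $\hat u^\top$ is $z^\top$ multiplied by a factor which is at least one. So
\begin{equation}\label{lower}
E(u)\ge E(\bar v)+Q_{\bar v}(f)+\int\omega|z'|^2+\int\beta ,
\end{equation}
where
\[
\beta=|dz'|^2-|d\bar v|^2|z'|^2+2\omega|z^\top|^2-\omega|z'|^2 .
\]
By \eqref{weights},
\begin{equation}\label{beta}
\beta\ge|dz'|^2-\tfrac12\omega|z|^4\ \text{ where }\rho\ge r,\qquad\beta\ge|dz'|^2-C\rho^{-2}\ \text{ on }M.
\end{equation}
Since $|z|\le|\hat u-\bar v|+2|f|$, \eqref{quartic} and \eqref{relax} give $\int\omega|z|^4\le C(r+\tau)$. Combining \eqref{hardy}, \eqref{lower} and \eqref{beta} with $E(\bar v)\ge E_\infty$, we find
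\begin{equation}\label{zbound}
E_\infty-E(u)+c\|z\|_{H^1}^2\le C(r+\tau).
\end{equation}
This proves \eqref{gap}.

\emph{Step 3. Refining the fit.} Consider any sequence of data as in the statement, with $r\to0$ and $\tau/r\to0$. We claim that, along a subsequence,
\begin{equation}\label{claim}
\liminf\ r^{-1}\int\beta\ge0 .
\end{equation}
Granting this, \eqref{hardy} and \eqref{lower} give $E(\bar v)-E_\infty+\int\omega|z'|^2=o(r)$. By \eqref{quartic} we may replace $z'$ here by $\hat u-\bar v$. Since $\Lambda(\rho+r/2)^{-2}\le16\omega$, the map $\bar v$ is eventually a $\delta$-fit at scale $r/2$. The existence of $\delta_1$ follows by contradiction.

It remains to prove \eqref{claim}. By \eqref{zbound}, $\|z\|^2_{H^1}\le Cr$. For fixed $R\ge1$, H\"older's and Sobolev's inequalities give
\begin{equation}\label{tail}
\int_{\rho\ge Rr}\beta\ge-C\|z\|_{L^6}^4\Big(\int_{\rho\ge Rr}\rho^{-6}\Big)^{1/3}\ge-\frac{Cr}R .
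\end{equation}
Rescale by $r$ about one of the at most $N$ points of $\sing\bar v$, and pass to a subsequence. Then $\bar v\to v_*$ in $C^1_{loc}(\R^3\setminus0)$ and $r^2\omega\to\omega_*$ locally uniformly, with $|dv_*|^2+\omega_*\le C|x|^{-2}$. Also $z'\rightharpoonup\zeta$ in $H^1_{loc}$, and by Hardy's inequality
\[
\|\zeta\|_*^2:=\int_{\R^3}|d\zeta|^2+|x|^{-2}|\zeta|^2<\infty .
\]
Because $\tau/r\to0$, the rescaled $f$ tends to zero in $L^8$. So $|v_*+\zeta|=1$ and $\hat u\to v_*+\zeta$. By (F2), $v_*$ locally minimizes $\int|dv|^2+\omega_*|v-v_*-\zeta|^2$. Expanding as in \eqref{identity}, we get
\begin{equation}\label{compare}
\int|d\xi|^2-|dv_*|^2|\xi|^2+2\omega_*\zeta^\top\cdot\xi+\omega_*\big(|\xi-\zeta|^2-|\zeta|^2\big)\ge0
\end{equation}
for all compactly supported $\xi\in H^1$ with $|v_*+\xi|=1$.

We approximate $\zeta$ by such $\xi$, using the projection method of \cite{HL}. For $|a|<\frac14$, let $\pi_a$ be the retraction onto $S^2$ along rays from $a$. Let $\chi_R$ be a standard cutoff between $B_R$ and $B_{2R}$, and put $\xi=\pi_a(v_*+\chi_R\zeta)-v_*$. Then $\xi=\zeta$ on $B_R$ and $|\xi|\le C|\chi_R\zeta|$. The mean of $|d\xi|^2$ over $a$ is at most
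\[
C\big(|d(\chi_R\zeta)|^2+|\zeta|^2|dv_*|^2\big).
\]
Where $|\chi_R\zeta|\le\frac12$ this holds because $\pi_a$ is uniformly smooth on the relevant region. Elsewhere it holds because $|d\pi_a(y)|\le C/|y-a|$ is square integrable in $a$. So for suitable $a=a(R)$ we have $\|\xi-\zeta\|_*\to0$ as $R\to\infty$.

In the limit, \eqref{compare} says that $\int_{\R^3}\beta_*\ge0$, where $\beta_*$ is $\beta$ formed from $v_*,\zeta,\omega_*$. By lower semicontinuity and dominated convergence, the lower limit of $r^{-1}\int\beta$ over the ball of radius $Rr$ about our point is at least $\int_{B_R}\beta_*$. Sum over the singular points, add \eqref{tail}, and let $R\to\infty$. This gives \eqref{claim}. \myqed

\begin{thm}\label{rate}
Let $n=3$, and let $N\ge1$ be the largest number of singular points of a minimizer. Then the smooth harmonic maps $u_j$ of Theorem \ref{exist} satisfy
\[
\lim_{j\to\infty}\frac1j\log\frac1{E_\infty-E(u_j)}=\frac{2\pi}{\sqrt7\,N}.
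\]
\end{thm}
\prf We first bound the gap from below. Let $w$ be a minimizer with $N$ singular points, and let $\ell'>2\pi/\sqrt7$, so that $\frac14+\pi^2/\ell'^2<2$. For small $s$, consider the function $\rho_w^{-1/2}\sin(\pi\log(s/\rho_w)/\ell')$. Restrict it to each of the shells $se^{-(k+1)\ell'}\le\rho_w\le se^{-k\ell'}$, $0\le k<K$, about each singular point. By Lemma \ref{almost}(3), if $s$ is small enough, these $NK$ sections satisfy
\[
Q_w(f)\le-c,\qquad\int|df|^2\le C,\qquad f^2\le Ce^{K\ell'},
\]
with constants independent of $K$. Use them in \eqref{test}, with $t^2$ a small fixed multiple of $e^{-K\ell'}$. We get $E_\infty-c_{NK}\ge ce^{-K\ell'}$. Since $c_j$ is monotone, the upper limit in the theorem is at most $\ell'/N$.

For the opposite bound, fix a small $r_0\le\delta_1$. If $J$ is large, every $u\in\cU$ which satisfies $E(u)\le E_\infty$ and (T1) is as close in $L^2$ to some minimizer as we wish, by weak compactness. We fix $J\ge J_0$ so that this minimizer is a $\delta$-fit for $u$ at scale $r_0$.

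Let $r_1=2^{-l}r_0$ with $l$ arbitrary. We shall use only the scales $r_0,r_0/2,\dots,r_1$. Let $K$ be the least integer with $s_1e^{-K\ell}\le r_1$, and put
\[
X=\{u\in\cU:E(u)\le E_\infty-2C_1r_1,\ \text{(T1) holds}\}.
\]

We construct a set $p(u)$ of at most $N$ points, depending continuously on $u\in X$, such that $p(\sigma u)=p(u)$ and
\begin{equation}\label{centers}
p(u)\text{ is $r$-close to $\sing v$ for every $\delta$-fit $v$ for $u$ at any of our scales $r$.}
\end{equation}
Fits depend only on $u'$, and all weights are at most $\Lambda r_1^{-2}$. So we can cover $X$ by finitely many neighborhoods $U_\alpha$ of points $u_\alpha\in X$, defined in terms of $u'$, such that every $\delta$-fit for an element of $U_\alpha$ is a $2\delta$-fit for $u_\alpha$ at the same scale. Choose a $2\delta$-fit $v_\alpha$ for $u_\alpha$ at the smallest of our scales at which there is one. If $u\in U_\alpha$ has a $\delta$-fit $v$ at scale $r$, then $\sing v_\alpha$ is $r$-close to $\sing v$, by Lemma \ref{fits}(1). Taking $r=r_0$, we see that the sets $\sing v_\alpha$ with $u\in U_\alpha$ fall into small, well separated clusters. Let $p(u)$ consist of the Riemannian centers of mass of these clusters, with weights given by a $\sigma$-invariant partition of unity subordinate to the $U_\alpha$. Small balls are convex, so \eqref{centers} holds.

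Now form the spherical means in (T2) about $p(u)$. They are continuous on $X$, since $X$ is bounded in $H^1$. On the open and closed part of $X$ where $\#p(u)=N'$, they take values in a vector bundle of rank $N'(K+1)$ over the manifold of unordered configurations. That manifold has dimension $3N'$, so the bundle embeds in a trivial one of rank $N(K+4)$. We obtain a continuous odd map $X\to\R^{N(K+4)}$, whose zero set $Z$ consists of the $u$ satisfying (T2) with $p=p(u)$.

Let $u\in Z$, and let $r$ be the smallest of our scales at which $u$ has a $\delta$-fit. Proposition \ref{main} applies, by \eqref{centers}. If $r>r_1$, it gives $\tau(f)>\delta_1r$. If $r=r_1$, then \eqref{gap} and the definition of $X$ give $\tau(f)\ge r$. In either case $f\ne0$ and
\[
\|f\|_{H^1}^2\le C_1(1+\delta_1^{-1})\tau(f).
\]
By Lemma \ref{sparse} there is a continuous odd map $Z\to\R^G\setminus\{0\}$, with $G$ independent of $r_1$.

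Extend the two odd maps to all of $L^2$, and adjoin the $J$ functionals of (T1). The resulting odd map has $J+N(K+4)+G$ components. It has no zero in $\cU$ of energy at most $E_\infty-2C_1r_1$. By Lemma \ref{borsuk},
\[
E_\infty-c_j<2C_1r_1\qquad\text{whenever}\qquad j\ge\frac N\ell\log\frac1{r_1}+C .
\]
Thus the lower limit in the theorem is at least $\ell/N$. Finally let $\ell$ and $\ell'$ tend to $2\pi/\sqrt7$. \myqed

The second half of the proof also applies when $N=0$, and then shows that $c_j=E_\infty$ for large $j$. So in dimension three the sequence $c_j$ is eventually constant exactly when all minimizers are smooth, and otherwise it determines $N$. For the unit ball with $\phi$ the identity, the only minimizer is $x/|x|$ \cite{BCL}, and the limit is $2\pi/\sqrt7$. This is also the constant found in \cite{FHW} for equivariant maps of degree one.

We close by comparing the ingredients used here with those listed at the end of \cite{CW}.
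\begin{enumerate}
\item The reflection may have an infinite-dimensional fixed set. Its minimizers take the place of the unique fixed point.
\item Infinite index need not be assumed. It follows from the presence of a singularity.
\item The Palais--Smale condition is needed only for an approximating functional, provided that its critical points of bounded energy and index are compact.
\item Neither the minimizers nor the other critical points need be nondegenerate.
\end{enumerate}

\end{document}
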